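\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title[Singularity theorems for the Ricci flow]{Singularity theorems for the Ricci flow on manifolds with more than one end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete manifold with nonnegative scalar curvature and more than one end becomes singular in finite time under the Ricci flow, unless it is a Ricci flat cylinder. This holds in every dimension, with no symmetry, asymptotic or noncollapsing assumption, and it contains the connectedness at infinity of gradient steady Ricci solitons. We bound the singular time explicitly in terms of a hypersurface separating the ends, and localize the bound to a singularity criterion on arbitrary manifolds. In dimension at least four, one end asymptotic to a cone of nonnegative scalar curvature forces a singularity whenever a second end is present, whatever the metric is elsewhere.
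\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the Ricci flow $\partial_t g=-2\Ric$ on a connected manifold $M^n$ is to decide from the initial metric whether a singularity will form. Denote the scalar curvature by $S$, and consider Perelman's operator and its quadratic form
\begin{equation*}
P:=-4\Delta+S,\qquad \F(w):=\int_M\left(4|\nabla w|^2+Sw^2\right).
\end{equation*}
We write $P\ge0$ if $\F(w)\ge0$ for all $w\in C_0^\infty(M)$. This is weaker than $S\ge0$. On a closed manifold, Perelman's monotonicity formula \cite{P} shows that a metric with $P\ge0$ is either Ricci flat or becomes singular in finite time.

On noncompact manifolds this dichotomy fails. The simplest counterexamples are gradient steady Ricci solitons, the complete manifolds on which the Bakry-\'Emery tensor
\begin{equation*}
\Ric_f:=\Ric+\Hess(f)
\end{equation*}
vanishes for some function $f$. They have $S\ge0$ and their flows exist for all time. Munteanu and Wang \cite{MW} proved, by studying the spectrum of the $f$-Laplacian, that a noncompact steady soliton has only one end unless it is a Ricci flat cylinder.

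In this paper we show that their theorem is a special case of a general obstruction to long time existence, in which self-similarity plays no role. We assume no bound on the curvature of the flow. A smooth Ricci flow $g(t)$, $0\le t<T$, will be called \emph{complete} if the space-time metric $dt^2+g(t)$ is complete on $M\times[0,t_1]$ for each $t_1<T$. This asks for more than completeness of the time slices. It is automatic when $g(0)$ is complete and the Ricci curvature is bounded from above on each $M\times[0,t_1]$, and it holds for the flow of every gradient steady soliton. In particular, it holds for Shi's maximal solution \cite{Sh} from a complete metric of bounded curvature, for which $T<\infty$ means that the curvature blows up.

Our main result says that manifolds with two or more ends obey the same dichotomy as closed ones.

\begin{theorem}\label{Main}
Let $(M,g(t))$, $0\le t<\infty$, be a complete Ricci flow. Assume that $g(0)$ has $S\ge0$, or more generally $P\ge0$. Then either $M$ has at most one end, or the flow is stationary and $M$ is isometric to $\mathbb{R}\times N$ with $N$ compact and Ricci flat.
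\end{theorem}

The coefficient $4$ in $P$ cannot be replaced by a larger constant independent of $n$.

\begin{example}
The hyperbolic metric $g=dr^2+e^{2r}g_{\mathbb{T}^{n-1}}$ on $\mathbb{R}\times\mathbb{T}^{n-1}$ has two ends, and its flow $(1+2(n-1)t)g$ exists for all time. Here $S=-n(n-1)$ and the bottom spectrum of $-\Delta$ is $(n-1)^2/4$. Thus $-\frac{4n}{n-1}\Delta+S\ge0$.
\end{example}

Passing to covering spaces gives further restrictions. They parallel Gannon's singularity theorem \cite{G} for nonsimply connected initial data in general relativity.

\begin{corollary}\label{Top}
In Theorem \ref{Main}, assume that $M$ is noncompact and $g(0)$ is not Ricci flat. Then every connected covering of $M$ has exactly one end, $\pi_1(E)\to\pi_1(M)$ is onto for the end $E$ of $M$ with respect to any compact smooth domain, and $H_{n-1}(M;\mathbb{Z}_2)=0$.
\end{corollary}

There is no such vanishing in codimension two, as the product of the cigar soliton with $\mathbb{T}^{n-2}$ shows.

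Theorem \ref{Main} comes from an explicit bound for the lifespan. We say that a closed embedded hypersurface $\Sigma$ is \emph{separating} if $M\setminus\Sigma$ is the disjoint union of two open sets $E_+$ and $E_-$, its sides, each with boundary $\Sigma$. It \emph{separates ends} if neither side is precompact. All hypotheses below refer to the metric $g(0)$, and $B_\Sigma(L)$ is the set of points at distance less than $L$ from $\Sigma$.

\begin{theorem}\label{Life}
Let $(M,g(t))$, $0\le t<T$, be a complete Ricci flow, let $\Sigma$ separate ends, and let $\kappa>0$.
\begin{enumerate}
\item[(i)] If $\F(w)\ge\kappa\int_\Sigma w^2$ for all $w\in C_0^\infty(M)$, then
\begin{equation*}
T\le\frac{\pi n^2}{\kappa^2}.
\end{equation*}
\item[(ii)] If, for some $L\ge34\sqrt n/\kappa$,
\begin{equation}\label{local}
\F(w)+\frac1{L^2}\int_Mw^2\ge\kappa\int_\Sigma w^2\quad\text{for all }w\in C_0^\infty(B_\Sigma(L)),
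\end{equation}
then $T\le(32n/\kappa)^2$.
\end{enumerate}
\end{theorem}

The best $\kappa$ in (i) is a Steklov type eigenvalue of $P$. The estimate is a codimension one counterpart of Perelman's bound $T\le n/(2\lambda)$ on closed manifolds, where $\lambda>0$ is the lowest eigenvalue of $P$. Part (ii) assumes nothing about the curvature outside $B_\Sigma(L)$. In Section \ref{Lifespan} we extend it to dumbbells and handles in closed manifolds.

\begin{example}
On $\mathbb{R}\times N$, with $N$ compact Einstein of scalar curvature $\sigma>0$, one has $\kappa=4\sqrt\sigma$ and $\kappa^2T=8(n-1)$. Next, consider the Schwarzschild manifold of dimension $n\ge3$. It consists of two copies of $\{r\ge1\}$ with the metric $V^{-2}dr^2+r^2g_{\mathbb{S}^{n-1}}$, $V=\sqrt{1-r^{2-n}}$, glued along the horizon $\Sigma$. The function $1-V$ is positive and harmonic on each copy, and $|\nabla V|=(n-2)/2$ on $\Sigma$. So (i) holds with $\kappa=4(n-2)$, and $T\le\pi n^2/(16(n-2)^2)$.
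\end{example}

Our next result replaces the global sign condition by a condition at infinity on a single end, in the spirit of the Witten-Yau theorem \cite{WY} for conformally compact Einstein manifolds. Let $N^{n-1}$ be a closed connected Riemannian manifold, and let $\lambda(N)$ be the lowest eigenvalue of $-4\Delta_N+S_N$. An end $(r_*,\infty)\times N$ is \emph{asymptotic to the cone over $N$} if the pullback of $R^{-2}g$ under $(r,y)\mapsto(Rr,y)$ converges to $dr^2+r^2g_N$ in $C^2_{loc}$ as $R\to\infty$.

\begin{theorem}\label{Cone}
Let $(M,g(t))$, $0\le t<T$, be a complete Ricci flow on a manifold with at least two ends. Assume that one end of $(M,g(0))$ is asymptotic to the cone over $N$, where $\lambda(N)\ge n+2$. Then $T<\infty$.
\end{theorem}

A cone with $S\ge0$ has $\lambda(N)\ge(n-1)(n-2)$, which is at least $n+2$ when $n\ge4$. So in these dimensions the theorem covers all such cones, and in particular asymptotically Euclidean and ALE ends. We do not claim that the threshold $n+2$ is optimal. Used at small scales, the same argument shows that a nontrivial fundamental group cannot be hidden in a small ball.

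\begin{corollary}\label{Sum}
Let $X$ be a Riemannian manifold of dimension $n\ge4$ and $p\in X$. There is $\delta_0>0$ such that the following holds for $\delta<\delta_0$. Let $Y^n$ be closed and not simply connected, and form $X\#Y$ inside $B_p(\delta)$. Then any complete Ricci flow on $X\#Y$ whose initial metric agrees with that of $X$ on $X\setminus B_p(\delta)$ has $T\le C(n)\delta^2$.
\end{corollary}

The proofs compare two rates of decay. Suppose the flow exists up to time $t$. By moving the base point from one end to another, we find a conjugate heat kernel which gives equal mass at time $0$ to the two sides of $\Sigma$. The Gaussian isoperimetric inequality then makes its integral over $\Sigma$ at least $(4\pi t)^{-1/2}$. On the other hand, its Perelman energy is at most $n/(2t)$. For large $t$ these two facts are incompatible with a trace inequality on $\Sigma$. The same competition between $t^{-1/2}$ and $t^{-1}$ is behind Fujita's theorem \cite{F} that positive solutions of $u_t=u_{xx}+u^2$ blow up on the line.

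Let us compare with earlier work. Neckpinches were constructed for warped products by Simon \cite{Si} and by Angenent and Knopf \cite{AK}. In dimension three, Hamilton \cite{H} detected singularities through the area of minimal spheres, and Balehowsky and Woolgar \cite{BW} adapted this to asymptotically flat manifolds. That method depends on the Gauss-Bonnet theorem. Y. Li \cite{L} proved that a flow from an asymptotically Euclidean metric with $S\ge0$ converges to $\mathbb{R}^n$ if it exists for all time. The result closest to ours is a recent estimate of Peachey \cite[Lemma 3.1]{Pe}, which also uses an intermediate value of a solution of the heat equation. It bounds the lifespan of a region containing a sufficiently long neck of positive scalar curvature, provided that along the flow $S\ge0$ and the boundary stays mean convex. Theorem \ref{Main} requires no long neck, and applies even when $g(0)$ is scalar flat.

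Here is the plan of the paper. Section \ref{Heat} contains the heat kernel estimates. Theorem \ref{Life} is proved in Section \ref{Lifespan}, and Theorem \ref{Cone} and Corollary \ref{Sum} in Section \ref{Conical}. Section \ref{Rigid} treats flows which exist for all time and establishes Theorem \ref{Main} and Corollary \ref{Top}.

\section{Heat kernel estimates}\label{Heat}

In this section we collect the estimates for the conjugate heat kernel on which the rest of the paper depends. On closed manifolds they are essentially known, and we indicate the sources as we go. We give proofs because no curvature bound is available here, not even a lower bound for $S$ at time $0$. Related estimates for flows of unbounded curvature appear in the work of Huang and Peng \cite{HP}.

Fix a complete Ricci flow and $t\in(0,T)$. The time variable is $s\in[0,t]$, and integrals at time $s$ are taken with respect to $g(s)$. Put
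\begin{equation*}
\Box:=\partial_s-\Delta,\qquad\Box^*:=-\partial_s-\Delta+S.
\end{equation*}
By Chen \cite[Corollary 2.3]{Ch}, the condition $S\ge0$ is preserved by the flow, and in all cases
\begin{equation}\label{chen}
S(\cdot,s)\ge-\frac n{2s}.
\end{equation}
Let $\bar d$ be the distance function of $ds^2+g(s)$ on $M\times[0,t]$. By completeness, for any space-time point $z$ the cut-off function
\begin{equation}\label{cutoff}
\chi:=\left(1-\varepsilon\,\bar d(z,\cdot)\right)_+
\end{equation}
has compact support. It satisfies $|\nabla\chi|\le\varepsilon$ and $|\partial_s\chi|\le\varepsilon$, and it increases to $1$ as $\varepsilon\downarrow0$.

\begin{lemma}\label{MP}
Let $u$ and $h$ be bounded smooth functions on $M\times[s_0,t]$.
\begin{enumerate}
\item[(i)] If $\Box u\le0$, then $u\le\sup_Mu(\cdot,s_0)$.
\item[(ii)] If $\Box h=0$ and $|\nabla h|$ is bounded at time $s_0$, then $|\nabla h|$ is bounded.
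\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{MP}]
Fix $p\in M$. The function $d(y,s):=d_{g(s)}(p,y)$ is continuous and proper on $M\times[0,t]$, so $\Ric$ is bounded on $\{d\le1\}$. Perelman's distance estimate \cite[Lemma 8.3(a)]{P} then gives $\Box d\ge-C$ on $\{d>1\}$ in the barrier sense. Take a smooth nondecreasing $\vartheta>0$ which is constant on $[0,2]$ and equals the identity on $[3,\infty)$. For large $C'$, the proper function $\rho:=\vartheta(d)+C's$ satisfies $|\nabla\rho|\le C$ and $\Box\rho\ge1$ in the barrier sense. Hence $u-\varepsilon\rho$ attains its maximum, and can do so only at $s=s_0$. Letting $\varepsilon\to0$ gives (i).

For (ii), let $\eta:=\zeta(\rho/A)$, where $\zeta$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\Box\eta\le CA^{-2}$ and $|\nabla\eta|^2\le CA^{-2}$ in the barrier sense. The Bochner formula along the Ricci flow reads
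\begin{equation}\label{bochner}
\Box|\nabla h|^2=-2|\Hess(h)|^2.
\end{equation}
Therefore, for large $A$,
\begin{equation*}
\Box\left(\eta^2|\nabla h|^2+h^2\right)\le\left(2\eta\Box\eta+6|\nabla\eta|^2-2\right)|\nabla h|^2\le0.
\end{equation*}
The argument for (i) applies to this bounded function, and (ii) follows on letting $A\to\infty$.
\end{proof}

Let $K(x,t;y,s)$ be the minimal heat kernel, the increasing limit of the Dirichlet heat kernels of an exhaustion of $M$; see \cite[Theorem 24.40]{CC}. Lemma \ref{MP}(i) implies that
\begin{equation}\label{mass}
\int_MK(x,t;y,s)\,dv_{g(s)}(y)=1,
\end{equation}
a fact due to Kuwada and Philipowski \cite{KP}. For a fixed $x\in M$ define, on $M\times[0,t)$,
\begin{equation*}
v=e^{-f}:=K(x,t;\cdot,\cdot),\qquad Q:=2\Delta f-|\nabla f|^2+S.
\end{equation*}
Then $\Box^*v=0$ and $P\sqrt v=Q\sqrt v$. At each time, integration by parts gives
\begin{equation}\label{ims}
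\F(\phi\sqrt v)=\int_M\left(|\phi\nabla f-2\nabla\phi|^2+S\phi^2\right)v=\int_M\left(Q\phi^2+4|\nabla\phi|^2\right)v
\end{equation}
for compactly supported Lipschitz functions $\phi$.

The operator $D:=-\partial_s-\Delta+2\nabla f\cdot\nabla$ satisfies $\Box^*(Zv)=(DZ)v$. Consequently, for $\psi$ Lipschitz and compactly supported in $M\times[0,t]$,
\begin{equation}\label{ibp}
-\frac d{ds}\int_M\psi Zv=\int_M\left(\psi DZ-Z\partial_s\psi-\langle\nabla\psi,\nabla Z\rangle+Z\langle\nabla\psi,\nabla f\rangle\right)v.
\end{equation}
We also use the pointwise form of Perelman's monotonicity formula \cite{P,KZ},
\begin{equation}\label{perelman}
DQ=-2|\Ric_f|^2\le-\frac2n(S+\Delta f)^2=-\frac1{2n}\left(Q+S+|\nabla f|^2\right)^2.
\end{equation}

On closed manifolds, estimates of the following kind were found by Kuang and Zhang \cite{KZ} and by Cao \cite{Ca}; see also \cite{LWZ}.

\begin{lemma}\label{Harnack}
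On $M\times[0,t)$ we have
\begin{equation*}
Q\le\frac{9n}{2(t-s)}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Harnack}]
Fix $0<3a<b<t$. On $M\times[a,b)$ set
\begin{equation*}
q(s):=\frac{3n}{2b}+\frac{2n}{b-\max\{s,b/3\}},\qquad U:=(Q-q)_+,\qquad Y:=U+|\nabla f|^2.
\end{equation*}
Since $q\le9n/(2(b-s))$, it suffices to prove $U=0$ and then let $a\to0$ and $b\to t$.

Consider a point where $U>0$. If $s>b/3$, then (\ref{chen}) gives $Q+S+|\nabla f|^2\ge Y+2n/(b-s)$. As $q'=2n/(b-s)^2$, it follows from (\ref{perelman}) that $D(Q-q)\le-Y^2/(2n)$. If $s<b/3$, then $q'=0$ and $Q+S+|\nabla f|^2\ge Y-k$, where $k:=n/(2a)$. Hence $(Q+S+|\nabla f|^2)^2\ge\frac12Y^2-k^2$. In both cases, $D(Q-q)$ is at most $0$ and also at most $(2k^2-Y^2)/(4n)$. So for every $0<\varepsilon\le1$,
\begin{equation*}
D(Q-q)\le\frac\varepsilon{4n}\left(2k^2-Y^2\right)\quad\text{where }U>0.
\end{equation*}
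The function $U^2$ is locally $C^{1,1}$ in space and Lipschitz in time, and almost everywhere
\begin{equation*}
D(U^2)\le\frac\varepsilon n\left(k^2U-\frac12U^3-U^2|\nabla f|^2\right)-2|\nabla U|^2.
\end{equation*}
Apply (\ref{ibp}) with $Z=U^2$ and $\psi=\chi^6$, where $\chi$ is given by (\ref{cutoff}) with the same $\varepsilon$. The terms involving derivatives of $\psi$ satisfy
\begin{align*}
-Z\partial_s\psi&\le6\varepsilon\chi^4U^2,\\
-\langle\nabla\psi,\nabla Z\rangle&\le2\chi^6|\nabla U|^2+18\varepsilon\chi^4U^2,\\
Z\langle\nabla\psi,\nabla f\rangle&\le\frac\varepsilon n\chi^6U^2|\nabla f|^2+9n\varepsilon\chi^4U^2.
\end{align*}
Writing $\xi:=\chi^2U$ and using (\ref{mass}), we obtain
\begin{equation*}
-\frac d{ds}\int_M\chi^6U^2v\le\varepsilon\int_M\left(\frac{k^2}n\xi+(24+9n)\xi^2-\frac1{2n}\xi^3\right)v\le C(n,k)\,\varepsilon.
\end{equation*}
Because $q\to\infty$ as $s\to b$, the function $U$ vanishes on the support of $\chi$ for $s$ near $b$. Thus $\int_M\chi^6U^2v\le C(n,k)\,b\,\varepsilon$ for all $s\in[a,b)$. Letting $\varepsilon\to0$ yields $U=0$.
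\end{proof}

In particular, Perelman's energy $F(s):=\int_MQv$ is well defined in $[-\infty,\infty)$ for $0\le s<t$. By (\ref{ims}) and monotone convergence,
\begin{equation}\label{limit}
F(s)=\lim_{\varepsilon\to0}\F(\chi\sqrt v).
\end{equation}

\begin{lemma}\label{Energy}
For $0<s<t$,
\begin{equation}\label{fisher}
\int_M|\nabla f|^2v\le\frac{9n}{2(t-s)}+\frac n{2s}
\end{equation}
and
\begin{equation}\label{mono}
F(0)+2\int_0^s\!\!\int_M|\Ric_f|^2v\le\frac n{2(t-s)}.
\end{equation}
In particular, $F(0)\le n/(2t)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Energy}]
At time $s>0$, the function $S$ is bounded below and $Q$ is bounded above. Take $\phi=\chi$ in (\ref{ims}) and let $\varepsilon\to0$. Fatou's lemma shows that $|\nabla f|^2$, $S$ and $Q$ are integrable against $v$. Dominated convergence then gives
\begin{equation}\label{twoF}
F(s)=\int_M\left(|\nabla f|^2+S\right)v.
\end{equation}
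Now (\ref{fisher}) follows from (\ref{chen}) and Lemma \ref{Harnack}.

Let $0\le s_1<s_2<t$, and choose a constant $c$ such that $Z:=c-Q\ge0$ on $M\times[s_1,s_2]$. Then $\Box^*(Zv)=2|\Ric_f|^2v$. Comparing $Zv$ with the solutions of the Dirichlet problems on an exhaustion of $M$, we get
\begin{equation*}
(Zv)(y,s_1)\ge\int_MK(\cdot,s_2;y,s_1)\,Zv+2\int_{s_1}^{s_2}\!\!\int_MK(\cdot,s;y,s_1)\,|\Ric_f|^2v\,ds.
\end{equation*}
Integrate in $y$ and use (\ref{mass}). Together with (\ref{perelman}), (\ref{twoF}) and the Cauchy-Schwarz inequality, this gives
\begin{equation}\label{mono2}
F(s_2)\ge F(s_1)+2\int_{s_1}^{s_2}\!\!\int_M|\Ric_f|^2v\ge F(s_1)+\frac2n\int_{s_1}^{s_2}F^2.
\end{equation}
Suppose $s_1>0$ and $F(s_1)>0$. The right hand side is a function $G(s_2)$ which is finite on $[s_1,t)$ and satisfies $G'\ge\frac2nG^2$. This forces $F(s_1)\le n/(2(t-s_1))$. Combining this bound with the first inequality of (\ref{mono2}) on $[0,s]$ proves (\ref{mono}).
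\end{proof}

The next lemma limits how far the mass of $v$ can travel.

\begin{lemma}\label{Drift}
Let $\psi$ be a compactly supported Lipschitz function on $M\times[0,t]$ with $|\nabla\psi|\le\alpha$ and $|\partial_s\psi|\le\beta$. Then
\begin{equation*}
\left|\psi(x,t)-\int_M\psi(\cdot,0)\,v(\cdot,0)\right|\le6\alpha\sqrt{nt}+\beta t.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Drift}]
By (\ref{ibp}) with $Z=1$ and by (\ref{fisher}),
\begin{equation*}
\left|\frac d{ds}\int_M\psi v\right|\le\beta+\alpha\left(\sqrt{\frac{9n}{2(t-s)}}+\sqrt{\frac n{2s}}\right).
\end{equation*}
The integral of the right hand side over $(0,t)$ is $\beta t+4\alpha\sqrt{2nt}$, and $\int_M\psi v\to\psi(x,t)$ as $s\to t$.
\end{proof}

Finally, we need the Gaussian isoperimetric inequality. The proof is the semigroup argument of Bakry and Ledoux \cite{BL}, which was carried over to the Ricci flow by Koirala \cite{Ko}.

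\begin{lemma}\label{Iso}
Let $\Sigma$ be a separating hypersurface. If $\int_{E_+}v=\frac12$ at time $0$, then at that time
\begin{equation*}
\int_\Sigma v\ge\frac1{\sqrt{4\pi t}}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Iso}]
Let $\Phi$ be the standard normal distribution function and $I:=\Phi'\circ\Phi^{-1}$. Then $II''=-1$, $I(0)=I(1)=0$ and $I(\frac12)=(2\pi)^{-1/2}$. Let $h_0:M\to[\delta,1-\delta]$ be smooth and locally constant outside a compact set, and let $h$ be the bounded solution of $\Box h=0$ with initial value $h_0$. With $c:=2(t-s)$, define
\begin{equation*}
J:=\sqrt{I(h)^2+c|\nabla h|^2}.
\end{equation*}
By Lemma \ref{MP}, $J$ is smooth and bounded on $M\times[0,t]$. From (\ref{bochner}) and $II''=-1$ we compute
\begin{equation*}
\Box J^2=-2\left(I'(h)^2|\nabla h|^2+c|\Hess(h)|^2\right).
\end{equation*}
Since $J\nabla J=I(h)I'(h)\nabla h+c\,\Hess(h)\nabla h$, the Cauchy-Schwarz inequality gives
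\begin{equation*}
|\nabla J|^2\le I'(h)^2|\nabla h|^2+c|\Hess(h)|^2.
\end{equation*}
Hence $2J\Box J=\Box J^2+2|\nabla J|^2\le0$. By Lemma \ref{MP}(i), $J$ lies below the bounded solution of the heat equation with the same initial value. Evaluating at $(x,t)$, we find
\begin{equation*}
I\left(\int_Mh_0v\right)\le\int_M\left(I(h_0)+\sqrt{2t}\,|\nabla h_0|\right)v,
\end{equation*}
where the integrals are taken at time $0$. By approximation, this remains true for $h_0$ with values in $[0,1]$. Now let $h_0$ be a monotone function of the signed distance to $\Sigma$ which equals the characteristic function of $E_+$ outside a thin collar. As the collar shrinks, the inequality becomes $I(\frac12)\le\sqrt{2t}\int_\Sigma v$.
\end{proof}

\section{Lifespan estimates}\label{Lifespan}

In this section we turn the existence of the flow up to time $t$ into a statement about the initial metric alone, and deduce Theorem \ref{Life}.

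To include closed manifolds, call a side of $\Sigma$ \emph{$r$-large} if either it is not precompact, or it contains a ball $B_p(8r)$ of $g(0)$ on which $|\mathrm{Rm}|\le r^{-2}$ and the injectivity radius is at least $r$. For the second alternative, and nowhere else, we use pseudolocality \cite{P,HP} in the form of \cite[Lemma 2.1]{Pe}. It provides $c(n)>0$ such that, for such a ball,
\begin{equation}\label{pseudo}
g(s)\ge\tfrac14g(0)\quad\text{on }B_p(r)\quad\text{whenever }s<T\text{ and }s\le c(n)r^2.
\end{equation}

\begin{proposition}\label{Key}
There is a constant $C_0(n)$ with the following property. Let $(M,g(s))$, $0\le s<T$, be a complete Ricci flow and $0<t<T$. Let $\Sigma$ be a separating hypersurface whose sides are $r$-large for some $r\ge C_0\sqrt t$. Then there is $x\in M$ such that $w:=K(x,t;\cdot,0)^{1/2}$ satisfies, on $(M,g(0))$,
\begin{equation}\label{key}
\int_Mw^2=1,\qquad Pw\le\frac{9n}{2t}\,w,\qquad\int_\Sigma w^2\ge\frac1{\sqrt{4\pi t}}.
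\end{equation}
If $\Sigma$ separates ends, this holds for every $t\in(0,T)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Key}]
Define
\begin{equation*}
m_\pm(x):=\int_{E_\pm}K(x,t;y,0)\,dv_{g(0)}(y).
\end{equation*}
These functions are lower semicontinuous by Fatou's lemma and add up to $1$, so they are continuous. We claim that each of them exceeds $\frac12$ somewhere. By symmetry it is enough to consider $m_+$.

Suppose that $E_+$ is not precompact. By completeness, for any $\varepsilon>0$ there is $x\in E_+$ such that $(x,t)$ has $\bar d$-distance greater than $1/\varepsilon$ from $\Sigma\times[0,t]$. The cut-off function (\ref{cutoff}) centered at $(x,t)$ is then supported in $E_+\times[0,t]$. Lemma \ref{Drift} gives
\begin{equation*}
m_+(x)\ge1-\varepsilon\left(6\sqrt{nt}+t\right),
\end{equation*}
which exceeds $\frac12$ for small $\varepsilon$.

Suppose instead that $E_+$ contains a ball $B_p(8r)$ as above. Take the time independent function $\psi=(1-d_{g(0)}(p,\cdot)/r)_+$. If $C_0$ is large, then $|\nabla\psi|\le2/r$ on $M\times[0,t]$ by (\ref{pseudo}), and Lemma \ref{Drift} gives $m_+(p)\ge1-12\sqrt{nt}/r>\frac12$. The claim follows.

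Since $M$ is connected, $m_+(x)=\frac12$ for some $x$. The three assertions are now (\ref{mass}), Lemma \ref{Harnack} and Lemma \ref{Iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Life}]
For (i), let $t<T$ and take $w$ from Proposition \ref{Key}. Apply the hypothesis to $\chi w$ and let $\varepsilon\to0$. By (\ref{limit}) and Lemma \ref{Energy},
\begin{equation*}
\frac\kappa{\sqrt{4\pi t}}\le\kappa\int_\Sigma w^2\le F(0)\le\frac n{2t}.
\end{equation*}
That is, $t\le\pi n^2/\kappa^2$.

For (ii), suppose that $T>t:=324\pi n^2/\kappa^2$, and take $w$ for this value of $t$. Let $\phi:=(1-d_{g(0)}(\Sigma,\cdot)/L)_+$. By approximation, (\ref{local}) applies to $\phi w$. Using (\ref{ims}) and (\ref{key}), we get
\begin{equation*}
\frac\kappa{\sqrt{4\pi t}}\le\int_M\left(Q\phi^2+4|\nabla\phi|^2+\frac{\phi^2}{L^2}\right)w^2\le\frac{9n}{2t}+\frac5{L^2}.
\end{equation*}
With our choice of $t$ this reads $\kappa\le\frac\kappa2+\frac{180\pi n}{\kappa L^2}$, or $\kappa^2L^2\le360\pi n$. Since $360\pi<34^2$, this contradicts the assumption on $L$. Hence $T\le324\pi n^2/\kappa^2\le(32n/\kappa)^2$.
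\end{proof}

The proof of (ii) uses Proposition \ref{Key} at a single time, so it has the following version for manifolds which may be closed.

\begin{corollary}\label{Closed}
Let $(M,g(t))$, $0\le t<T$, be a complete Ricci flow, and let $\Sigma$ be a closed hypersurface satisfying (\ref{local}) with $\kappa>0$ and $L\ge34\sqrt n/\kappa$. Then $T\le(32n/\kappa)^2$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\Sigma$ is separating and its sides are $r$-large for some $r\ge32nC_0/\kappa$.
\item[(b)] $\Sigma$ is connected and two-sided, $M\setminus\Sigma$ is connected, and $B_\Sigma(L)$ lies in a collar of $\Sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{Closed}]
In case (a) the preceding proof applies without change. In case (b), pass to the infinite cyclic covering defined by $\Sigma$. The lifted flow is complete, the collar lifts isometrically, and each lift of $\Sigma$ separates ends. So Theorem \ref{Life}(ii) applies there.
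\end{proof}

Some assumption on both sides is necessary. The Bryant soliton contains arbitrarily long almost cylindrical regions, and it never becomes singular.

\section{Conical ends}\label{Conical}

In this section we prove Theorem \ref{Cone} and Corollary \ref{Sum}. The point is that a function with the first two properties in (\ref{key}) has small integral over small cross sections of a cone, whatever is attached near the vertex.

\begin{proposition}\label{Annulus}
Assume $\lambda(N)\ge n+2$. There are constants $0<\varepsilon<r_0<1$, depending only on $N$, with the following property. Let $g$ be a metric on $A_\varepsilon:=(\varepsilon,3)\times N$ which is $\varepsilon$-close in $C^2$ to $dr^2+r^2g_N$. If $w>0$ is smooth, $Pw\le\frac{9n}2w$ on $A_\varepsilon$ and $\int_{A_\varepsilon}w^2\le1$, then
\begin{equation*}
\int_{\{r=r_0\}}w^2<\frac1{\sqrt{4\pi}}.
\end{equation*}
\end{proposition}

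\begin{proof}[Proof of Proposition \ref{Annulus}]
Put $b:=9n/8$ and fix $r_0\in(0,1)$ with
\begin{equation}\label{r0}
(1+b)^2r_0^2<(4\pi)^{-1/2}.
\end{equation}
Suppose the conclusion fails for a sequence $\varepsilon_j\to0$, with metrics $g_j$ and functions $w_j$. Multiplying $Pw_j\le4bw_j$ by $\phi^2w_j$, where $\phi$ has compact support, gives
\begin{equation*}
\F(\phi w_j)\le4\int\left(b\phi^2+|\nabla\phi|^2\right)w_j^2.
\end{equation*}
So $w_j$ is bounded in $H^1_{loc}((0,3)\times N)$. A subsequence converges weakly in $H^1_{loc}$, and strongly in $L^2_{loc}$ and in $L^2(\{r=r_0\})$. The limit $w\ge0$ satisfies $Pw\le4bw$ weakly on the exact cone. Define
\begin{equation*}
u(r):=\left(\int_Nw(r,\cdot)^2\right)^{1/2},\qquad\omega(r):=r^{\frac{n-1}2}u(r).
\end{equation*}
These functions lie in $H^1_{loc}(0,3)$, and
\begin{equation}\label{omega}
\int_0^3\omega^2\,dr\le1,\qquad\omega(r_0)^2\ge(4\pi)^{-1/2}.
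\end{equation}

The scalar curvature of the cone is $r^{-2}(S_N-(n-1)(n-2))$. Let $\eta(r)\ge0$ be smooth with compact support in $\{u>0\}$, and test $Pw\le4bw$ against $\eta w/u$. Using $uu'=\int_Nw\,\partial_rw$, the inequality $(u')^2\le\int_N(\partial_rw)^2$ and the definition of $\lambda(N)$, we find
\begin{equation*}
\int_0^3\left(4u'\eta'+\frac{\lambda(N)-(n-1)(n-2)}{r^2}\,u\eta-4bu\eta\right)r^{n-1}dr\le0.
\end{equation*}
In terms of $\omega$, this says that $-4\omega''+(\lambda(N)-n+1)r^{-2}\omega\le4b\omega$. Since $\lambda(N)-n+1\ge3$, we conclude that
\begin{equation}\label{ode}
-\omega''+\frac3{4r^2}\,\omega\le b\,\omega\quad\text{weakly on }\{\omega>0\}.
\end{equation}

The operator on the left annihilates $r^{3/2}$ and $r^{-1/2}$, and it has the Green's function
\begin{equation*}
G(r,r'):=\tfrac12\min\{r,r'\}^{3/2}\max\{r,r'\}^{-1/2}\le\tfrac12r.
\end{equation*}
Thus, for $\theta>0$, the positive function
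\begin{equation*}
W(r):=r^{3/2}+\theta r^{-1/2}+b\int_0^2G(r,r')\,\omega(r')\,dr'
\end{equation*}
solves $-W''+\frac3{4r^2}W=b\omega$ on $(0,2)$. By the integral bound in (\ref{omega}), there is $\bar r\in[1,2]$ with $\omega(\bar r)\le1$, and there is a sequence $r_i\to0$ with $r_i\,\omega(r_i)^2\to0$. So $\omega\le W$ at $\bar r$, and at $r_i$ for large $i$. By (\ref{ode}), $\omega-W$ is convex on each interval in $(0,2)$ where it is positive. Hence $\omega\le W$ on $[r_i,\bar r]$. Evaluating at $r_0$ and letting $\theta\to0$, we arrive at
\begin{equation*}
\omega(r_0)\le r_0^{3/2}+\frac{br_0}2\int_0^2\omega\,dr\le(1+b)r_0.
\end{equation*}
This contradicts (\ref{r0}) and (\ref{omega}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cone}]
Suppose $T=\infty$. For large $R$, the initial metric of the flow $R^{-2}g(R^2s)$ contains an annulus $A_\varepsilon$ as in Proposition \ref{Annulus}. Because $M$ has another end, the cross section $\Sigma=\{r=r_0\}$ separates ends. Proposition \ref{Key} with $t=1$ now produces a function which Proposition \ref{Annulus} forbids.
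\end{proof}

\begin{proof}[Proof of Corollary \ref{Sum}]
Take $\varepsilon$ and $r_0$ from Proposition \ref{Annulus} for the unit sphere $N=\mathbb{S}^{n-1}$, and set $R:=\delta/\varepsilon$. For small $\delta$, the annulus $B_p(3R)\setminus\overline{B_p(\delta)}$ with its metric scaled by $R^{-2}$ satisfies the hypothesis of that proposition. It lifts isometrically to the universal covering $\widetilde M$ of $X\#Y$. Let $\Sigma$ be the corresponding lift of $\partial B_p(r_0R)$. It is separating, since $\widetilde M$ is simply connected.

The lifts of $\partial B_p(\delta)$ cut $\widetilde M$ into pieces which cover either $X\setminus B_p(\delta)$ or $Y$ minus a ball. As $\pi_1(Y)\ne1$, every piece of the second kind has at least two boundary spheres. Therefore each side of $\Sigma$ contains a covering of $X\setminus B_p(3R)$, and hence an isometric copy of a fixed small ball of $X$ away from $p$. So both sides are $r$-large for some $r>0$ independent of $\delta$ and $Y$. For small $\delta$ we have $r\ge C_0R$. If $T>R^2$, then Proposition \ref{Key} on $\widetilde M$ with $t=R^2$ contradicts Proposition \ref{Annulus} after scaling. Thus $T\le\delta^2/\varepsilon^2$.
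\end{proof}

\section{Rigidity}\label{Rigid}

In this section we study flows which exist for all time. A manifold with at least two ends contains a hypersurface which separates ends, namely the boundary of one end with respect to a large compact smooth domain. We begin with the case $S\ge0$ of Theorem \ref{Main}.

\begin{lemma}\label{Nonneg}
A complete Ricci flow on $M\times[0,\infty)$ with $S\ge0$ at time $0$ is Ricci flat if $M$ has at least two ends.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Nonneg}]
We have $S\ge0$ at all times and $\Box S=2|\Ric|^2$. If $\Ric$ does not vanish identically, the strong maximum principle gives a time $t_0$ at which $S>0$ on $M$. Let $\Sigma$ separate ends. On a compact collar of $\Sigma$, the scalar curvature of $g(t_0)$ has a positive lower bound. The trace inequality on this collar yields $\kappa>0$ such that $\F(w)\ge\kappa\int_\Sigma w^2$ at time $t_0$, for all $w\in C_0^\infty(M)$. This contradicts Theorem \ref{Life}(i) for the flow $g(t_0+s)$.
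\end{proof}

Let us check that this recovers the theorem of \cite{MW} in full. A complete gradient steady soliton has $S\ge0$ by \cite{Ch,Z}, and $S+|\nabla f|^2$ is constant by \cite{H}. So $\nabla f$ is bounded. If $\varphi_s$ is its flow, then $g(s)=\varphi_s^*g$ is a Ricci flow defined for all $s$. The map $(y,s)\mapsto(\varphi_s(y),s)$ is bi-Lipschitz from $ds^2+g(s)$ to $ds^2+g$. Thus the flow is complete, and Lemma \ref{Nonneg} shows that a gradient steady soliton with at least two ends is Ricci flat.

Under the weaker assumption $P\ge0$, the heat kernels will give approximate soliton potentials. The next lemma passes to the limit.

\begin{lemma}\label{Approx}
Let $(M,g)$ be complete with at least two ends. If there are smooth functions $f_j$ with $\Ric+\Hess(f_j)\to0$ in $L^2_{loc}$, then $M$ is Ricci flat.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Approx}]
It suffices to show that $M$ is a gradient steady soliton. Fix a ball $B$ and put $a_j:=\|\nabla f_j\|_{L^2(B)}$. On each compact connected smooth domain $\Omega\supset B$, the Poincar\'e inequality for $|\nabla f_j|$ gives
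\begin{equation*}
\|\nabla f_j\|_{L^2(\Omega)}\le C(\Omega)\left(a_j+\|\Hess(f_j)\|_{L^2(\Omega)}\right).
\end{equation*}
After subtracting constants, $f_j/(1+a_j)$ is therefore bounded in $H^2_{loc}$.

If $a_j$ has a bounded subsequence, then a subsequence of $f_j$ converges weakly in $H^2_{loc}$ to a solution of $\Ric_f=0$. This solution is smooth, since $\Delta f=-S$.

If $a_j\to\infty$, then a subsequence of $f_j/a_j$ converges in $H^1_{loc}$ to a nonconstant function with vanishing Hessian. Hence $M=\mathbb{R}\times N$ isometrically, and $N$ is compact because $M$ has at least two ends. The slices $\{r\}\times N$ are totally geodesic. By Fubini's theorem, on some slice and along a subsequence, $\Ric_N+\Hess_N(f_j)\to0$ in $L^2(N)$. As $N$ is compact, these restrictions are bounded in $H^2(N)$ modulo constants. A weak limit $f$ satisfies $\Ric_N+\Hess_N(f)=0$, and it is again a smooth soliton potential on $M$.
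\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Assume that $M$ has at least two ends, and let $\Sigma$ separate ends. Fix $s_0>0$ and let $t>2s_0+2$. Apply Proposition \ref{Key} to the flow restarted at time $s_0+1$. It gives a point $x_t$ such that $v_t=e^{-f_t}:=K(x_t,t;\cdot,\cdot)$ satisfies
\begin{equation*}
\int_\Sigma v_t(\cdot,s_0+1)\ge\frac1{\sqrt{4\pi t}}.
\end{equation*}
Each $v_t$ is a positive solution of $\Box^*v=0$ on $M\times[0,s_0+2]$, and the coefficients of this equation do not depend on $t$. By the local parabolic Harnack inequality, for each compact $\Omega\subset M$ there is $c>0$, independent of $t$, such that
\begin{equation}\label{lower}
v_t\ge\frac c{\sqrt t}\quad\text{on }\Omega\times[0,s_0].
\end{equation}

On the other hand, $P\ge0$ and (\ref{limit}) imply that $F(0)\ge0$ for each $v_t$. So (\ref{mono}) gives
\begin{equation*}
2\int_0^{s_0}\!\!\int_M|\Ric+\Hess(f_t)|^2\,v_t\le\frac n{2(t-s_0)}\le\frac nt.
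\end{equation*}
Combining this with (\ref{lower}), we obtain
\begin{equation*}
\int_0^{s_0}\!\!\int_\Omega|\Ric+\Hess(f_t)|^2\le\frac n{2c\sqrt t}.
\end{equation*}
The right hand side is summable along $t_j=j^4$. Taking a countable exhaustion by sets $\Omega$, we see that for almost every $s\in[0,s_0]$,
\begin{equation*}
\Ric+\Hess(f_{t_j})\to0\quad\text{in }L^2_{loc}(M,g(s)).
\end{equation*}
By Lemma \ref{Approx}, $g(s)$ is Ricci flat for these $s$, and so for all $s\in[0,s_0]$ by continuity. Since $s_0$ is arbitrary, the flow is stationary. A complete manifold with two ends contains a line, so the Cheeger-Gromoll theorem \cite{CG} gives $M=\mathbb{R}\times N$ with $N$ Ricci flat. The factor $N$ is compact, for otherwise $M$ would have one end.
\end{proof}

We finish with the topological consequences.

\begin{proof}[Proof of Corollary \ref{Top}]
On a complete noncompact manifold, $P\ge0$ is equivalent to the existence of a positive solution of $Pu=0$; see \cite{FS}. Hence this condition passes to coverings, as does completeness of the flow. By Theorem \ref{Main}, every connected covering of $M$ has exactly one end.

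Let $\widehat M$ be the covering associated with the image of $\pi_1(E)$ in $\pi_1(M)$. One component of the preimage of $\overline E$ is a homeomorphic copy of $\overline E$, so it is noncompact and has compact boundary. If $\widehat M\ne M$, the preimage has another component, which is also noncompact. Then $\widehat M$ has at least two ends, which is impossible. Thus $\pi_1(E)\to\pi_1(M)$ is onto.

Finally, consider the exact sequence with $\mathbb{Z}_2$ coefficients
\begin{equation*}
H^0(M)\to\varinjlim H^0(M\setminus\Omega)\to H^1_c(M)\to H^1(M)\to\varinjlim H^1(M\setminus\Omega),
\end{equation*}
where the limits run over compact sets $\Omega$. By what was just shown, the first map is onto and the last is injective. So $H^1_c(M;\mathbb{Z}_2)=0$, and $H_{n-1}(M;\mathbb{Z}_2)=0$ by Poincar\'e duality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S. Angenent and D. Knopf, An example of neckpinching for Ricci flow on $S^{n+1}$, Math. Res. Lett. 11 (2004), 493--518.

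\bibitem{BL} D. Bakry and M. Ledoux, L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, Invent. Math. 123 (1996), 259--281.

\bibitem{BW} T. Balehowsky and E. Woolgar, The Ricci flow of the $\mathbb{RP}^3$ geon and noncompact manifolds with essential minimal spheres, arXiv:1004.1833.

\bibitem{Ca} X. Cao, Differential Harnack estimates for backward heat equations with potentials under the Ricci flow, J. Funct. Anal. 255 (2008), 1024--1038.

\bibitem{CG} J. Cheeger and D. Gromoll, The splitting theorem for manifolds of nonnegative Ricci curvature, J. Differential Geom. 6 (1971), 119--128.

\bibitem{Ch} B.-L. Chen, Strong uniqueness of the Ricci flow, J. Differential Geom. 82 (2009), 363--382.

\bibitem{CC} B. Chow et al., The Ricci flow: techniques and applications, Part III, Math. Surveys Monogr. 163, Amer. Math. Soc., 2010.

\bibitem{FS} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature, Comm. Pure Appl. Math. 33 (1980), 199--211.

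\bibitem{F} H. Fujita, On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$, J. Fac. Sci. Univ. Tokyo Sect. I 13 (1966), 109--124.

\bibitem{G} D. Gannon, Singularities in nonsimply connected space-times, J. Math. Phys. 16 (1975), 2364--2367.

\bibitem{H} R. Hamilton, The formation of singularities in the Ricci flow, Surveys in Differential Geometry II, International Press, 1995, 7--136.

\bibitem{HP} S. Huang and Z. Peng, Local entropy and pseudolocality for complete Ricci flows, arXiv:2612.05623.

\bibitem{Ko} R. Koirala, Sharp Gaussian isoperimetry along a Ricci flow, arXiv:2605.21193.

\bibitem{KZ} S. Kuang and Q. S. Zhang, A gradient estimate for all positive solutions of the conjugate heat equation under Ricci flow, J. Funct. Anal. 255 (2008), 1008--1023.

\bibitem{KP} K. Kuwada and R. Philipowski, Non-explosion of diffusion processes on manifolds with time-dependent metric, Math. Z. 268 (2011), 979--991.

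\bibitem{L} Y. Li, Ricci flow on asymptotically Euclidean manifolds, Geom. Topol. 22 (2018), 1837--1891.

\bibitem{LWZ} J. Lu, Y. Wu and Q. S. Zhang, Backward Harnack inequality and Hamilton estimates for heat type equations, arXiv:2508.19680.

\bibitem{MW} O. Munteanu and J. Wang, Smooth metric measure spaces with nonnegative curvature, Comm. Anal. Geom. 19 (2011), 451--486.

\bibitem{Pe} L. T. Peachey, Complete Riemannian manifolds admitting no complete Ricci flow, arXiv:2612.26535.

\bibitem{P} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem{Sh} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, J. Differential Geom. 30 (1989), 223--301.

\bibitem{Si} M. Simon, A class of Riemannian manifolds that pinch when evolved by Ricci flow, Manuscripta Math. 101 (2000), 89--114.

\bibitem{WY} E. Witten and S.-T. Yau, Connectedness of the boundary in the AdS/CFT correspondence, Adv. Theor. Math. Phys. 3 (1999), 1635--1655.

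\bibitem{Z} Z.-H. Zhang, On the completeness of gradient Ricci solitons, Proc. Amer. Math. Soc. 137 (2009), 2755--2759.

\end{thebibliography}

\end{document}
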